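\documentclass[12pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Jo}{\mathfrak{J}}
\newcommand{\Sl}{\mathfrak{S}}
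\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Ro}{\mathring{R}}

\title{Rigidity and nonlinear stability of Einstein metrics on
symmetric spaces of compact type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We show that the Einstein metric of every irreducible symmetric space
of compact type is isolated in the moduli space. We also show that
$E_6/F_4$, although linearly stable, is not a local maximum of the
Einstein--Hilbert action among metrics of constant scalar curvature
and fixed volume. Together with earlier work, this settles the rigidity
problem and the nonlinear stability problem for simply connected
irreducible symmetric spaces of compact type.

\textit{MSC (2020):} 53C24, 53C25, 53C35, 58D27.

\textit{Keywords:} Symmetric spaces, Einstein metrics, Rigidity,
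Stability.
\end{abstract}

\section{Introduction}

Let $(M,g)$ be a closed Einstein manifold of dimension $n\geq3$ with
$\Ric=Eg$. Then $g$ is a critical point of the Einstein--Hilbert action
\[S(g)=\int_M\scal_g\vol_g\]
on the set $\Sl$ of metrics with constant scalar curvature and the same
volume as $g$. The second variation is governed by the Lichnerowicz
Laplacian $\Delta_L$ on tt-tensors, the symmetric $2$-tensors with
vanishing trace and divergence. One calls $g$ \emph{linearly stable} if
$\Delta_L\geq2E$ on tt-tensors, and \emph{strictly linearly stable} if
$\Delta_L>2E$ there. The tt-eigentensors with eigenvalue $2E$ form the
space $\varepsilon(g)$ of \emph{infinitesimal Einstein deformations}.

If $\varepsilon(g)\neq0$, the linear theory leaves two questions open.
The first is whether $g$ is \emph{nonlinearly stable}, that is, a local
maximum of $S$ on $\Sl$. The second is whether $g$ is \emph{rigid},
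that is, whether all nearby Einstein metrics are isometric to multiples
of $g$.

For symmetric spaces, the linear theory is due to N.~Koiso \cite{Ko1}
and was completed by U.~Semmelmann and G.~Weingart \cite{SW} and by
P.~Schwahn \cite{Sc}. We recall the part that concerns us.

\begin{thm}\label{linear}
Let $M=G/K$ be a simply connected irreducible symmetric space of
compact type and dimension at least $3$.
\begin{enumerate}
\item We have $\varepsilon(g)\neq0$ exactly for
\[\SU(r)/\SO(r),\quad\SU(r),\quad\SU(2r)/\Sp(r)\quad(r\geq3),\]
\[E_6/F_4,\qquad\Gr_p(\C^{p+q})\quad(p,q\geq2).\]
In these cases $\varepsilon(g)\cong\g$ as a $G$-module.
\item All of these spaces are linearly stable.
\end{enumerate}
\end{thm}

The cases $\SU(r)$ and $E_6/F_4$ of the second statement are the main
theorem of \cite{Sc}. The deformation problem has since been solved to
second order: for $\SU(r)$ by Batat, Hall, Murphy and Waldron
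\cite{BHMW}, for the Grassmannians by Nagy and Semmelmann \cite{NS},
Hall \cite{Ha} and Schwahn and Semmelmann \cite{SS1}, and for the other
two families by Hall, Schwahn and Semmelmann \cite{HSS}. The next
theorem collects these results. For the instability statement, see
\cite[6.3, 6.4]{HSS}.

\begin{thm}\label{second}
\begin{enumerate}
\item Each space in Theorem~\ref{linear} other than $E_6/F_4$ has
infinitesimal Einstein deformations that are not integrable to second
order, and is nonlinearly unstable.
\item The spaces $\SU(r)$ and $\SU(r)/\SO(r)$ with $r$ odd, and
$\Gr_p(\C^{p+q})$ with $p+q$ odd, are rigid.
\end{enumerate}
\end{thm}

On all the other spaces of the list, some nonzero deformations are
integrable to second order. On $E_6/F_4$ all of them are \cite{Ko2}.
Rigidity therefore remained undecided for
\[\SU(2k),\quad\SU(2k)/\SO(2k)\quad(k\geq2),\qquad
\SU(2r)/\Sp(r)\quad(r\geq3),\]
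\[\Gr_p(\C^{p+q})\quad(p,q\geq2,\ p+q\text{ even}),\qquad E_6/F_4,\]
and so did the nonlinear stability of $E_6/F_4$. We decide all of these
cases.

\begin{thm}\label{main1}
Let $(M,g)$ be a closed Riemannian manifold of dimension at least $3$
whose universal cover is an irreducible symmetric space of compact
type. Then $g$ is rigid. Moreover, no nonzero infinitesimal Einstein
deformation of $g$ is integrable to third order.
\end{thm}

\begin{thm}\label{main2}
The space $E_6/F_4$ is nonlinearly unstable. More precisely, for every
$h\in\varepsilon(g)$ there is a curve $g_t$ in $\Sl$ with $g_0=g$,
$\dot g_0=h$ and
\[S(g_t)=S(g)\Big(1+\frac{81}{81536}\|h\|^4t^4+O(t^5)\Big),\]
where $\|h\|^2$ is the mean value of $h_{ij}h^{ij}$.
\end{thm}

Strict linear stability implies nonlinear stability, which implies
linear stability (see \cite[\S2.1]{SS2}). Theorems~\ref{linear},
\ref{second} and \ref{main2} thus give the following classification.

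\begin{cor}
A simply connected irreducible symmetric space of compact type, other
than a round sphere, is nonlinearly stable if and only if it is
strictly linearly stable.
\end{cor}

A higher order obstruction on $\SU(2k)$ was anticipated in \cite{BHMW},
and the need for the third order is pointed out in \cite{SS1}. Among
left-invariant metrics, the bi-invariant metric of $\SU(r)$ is isolated
by a result of Derdzinski and Gal \cite{DG}. The general third order
Einstein equation was recently derived by Nagy \cite{Na}, who applies
it to negative K\"ahler--Einstein metrics. We do not use it. Instead we
compute a single fourth order coefficient of the action. Similar in
spirit is the work of Li and Zhang \cite{LZ}, where a third order
obstruction shows that complex projective spaces are rigid as Ricci
solitons. The description of four of the five types of spaces by Jordan
algebras is taken from \cite{HSS}.

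Section~\ref{sec:prelim} contains the notation. In
Section~\ref{sec:red} we reduce both theorems to the positivity of a
quartic polynomial on a cone in $\g$. We compute it for the spaces
coming from Jordan algebras in Section~\ref{sec:jordan}, and for the
Grassmannians in Section~\ref{sec:grass}. The general statements of
Section~\ref{sec:red} are proved in the Appendix.

\section{Preliminaries}\label{sec:prelim}

From now on, $(M^n,g)$ is one of the spaces listed in
Theorem~\ref{linear}. We identify symmetric $2$-tensors with
endomorphisms and set $\langle U,V\rangle=\tr(UV)$. A function that is
added to a tensor stands for that multiple of $g$. Integrals without a
specified measure are mean values over $(M,g)$, and
$(U,V)=\int\langle U,V\rangle$. The letters $e_i$ denote an orthonormal
basis. Our sign conventions are $\delta=-\dv$, $\Delta=\delta d$ and
\[R(x,y)=[\nabla_x,\nabla_y]-\nabla_{[x,y]},\qquad
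(\Ro U)x=\sum_iR(x,e_i)Ue_i.\]
The image of the adjoint $\delta^*$ consists of the Lie derivatives of
$g$.

On tensors of any type we put $\D=\Delta_L-2E$. On symmetric
$2$-tensors, $\D=\nabla^*\nabla-2\Ro$. Since $\Delta_L$ is the Casimir
operator of $G$ (see \cite[\S3]{Sc}), the operator $\D$ commutes with
$\nabla$ and with invariant bundle maps, and it annihilates every
tensor field that depends linearly and equivariantly on $\xi\in\g$. For
$U,V\in\im\D=(\ker\D)^\perp$, let
\[\G(U,V)=(U,\D^{-1}V),\]
where $\D^{-1}$ takes values in $\im\D$. We use the same notation for
functions, so that $\G(fg,V)=\G(f,\tr V)$.

\begin{defn}
An element $h\in\varepsilon(g)$ is \emph{integrable to order $k$} if
there is a curve of metrics with $g_0=g$, $\dot g_0=h$ and
$\Ric_{g_t}-Eg_t=O(t^{k+1})$. We write $\Q\subset\varepsilon(g)$ for
the cone of elements that are integrable to second order.
\end{defn}

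By rescaling, it makes no difference whether one fixes the Einstein
constant or the volume. Accordingly we work with
\[F(\tilde g)=\frac1{\Vol(M,g)}\int_M
\big(\scal_{\tilde g}-(n-2)E\big)\vol_{\tilde g},\]
whose critical points are the metrics with
$\Ric_{\tilde g}=E\tilde g$.

\section{The reduced functional}\label{sec:red}

The first lemma is the usual Lyapunov--Schmidt reduction.

\begin{lem}\label{reduction}
Near $0\in\varepsilon(g)$ there is a smooth isometry-invariant function
\[\Phi(h)=F(g)+\Phi_3(h)+\Phi_4(h)+O(|h|^5),\]
with $\Phi_j$ a homogeneous polynomial of degree $j$, that has the
following properties.
\begin{enumerate}
\item If $0$ is an isolated critical point of $\Phi$, then $g$ and all
its Riemannian quotients are rigid.
\item $\Q$ is the set of critical points of $\Phi_3$.
\item If $g_0=g$, $\dot g_0\in h+\im\delta^*$ and
$\Ric_{g_t}-Eg_t=O(t^3)$, then $h\in\Q$ and
$F(g_t)=F(g)+\Phi_4(h)t^4+O(t^5)$.
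\end{enumerate}
\end{lem}

The algebra $\mathfrak e_6$ has no invariant cubic form, so $\Q=\g$ for
$E_6/F_4$. In the other cases, Theorem~\ref{second} gives
$\Phi_3\neq0$. Hence, on each simple ideal $\mathfrak{su}(m)$ of $\g$,
the cubic $\Phi_3$ is a nonzero multiple of $\mathrm i\tr\xi^3$. (For
$M=\SU(r)$, the two ideals are exchanged by inversion, which is an
isometry.) This recovers the known description
\begin{equation}\label{cone}
\Q=\{\xi\in\g:\text{ each simple component of $\xi$ has scalar
square}\}.
\end{equation}

\begin{prop}\label{criterion}
Suppose that $\Phi_4>0$ on $\Q\setminus\{0\}$. Then $0$ is an isolated
critical point of $\Phi$, and no nonzero $h\in\varepsilon(g)$ is
integrable to third order. Every $h\in\Q$ is tangent to a curve $g_t$
in $\Sl$ with
\[S(g_t)=S(g)\Big(1+\frac{\Phi_4(h)}{nE}t^4+O(t^5)\Big).\]
\end{prop}

To evaluate $\Phi_4$, we may use a curve that is Einstein only to first
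order.

\begin{lem}\label{quartic}
Let $g_0=g$, $\dot g_0\in\pm h+\im\delta^*$ with $h\in\varepsilon(g)$,
and
\[\Ric_{g_t}-Eg_t=t^2(Q+\rho g)+O(t^3),\]
where the tensor $Q$ and the function $\rho$ lie in $\im\D$. Let $F_4$
be the coefficient of $t^4$ in $F(g_t)$. Then
\[\Phi_4(h)=F_4+\G(Q,Q)-\tfrac12\G(\tr Q,\tr Q)-(n-2)\G(\rho,\tr Q)
-\tfrac{n(n-2)}2\G(\rho,\rho).\]
\end{lem}

We describe a metric $\tilde g$ by the endomorphism
$\Gamma=(\vol_{\tilde g}/\vol_g)\,\tilde g^{-1}$. For a symmetric
$2$-tensor $u$, put $\Theta_vw=(\nabla_wu)v$ and define symmetric
$2$-tensors by
\begin{gather*}
\mathsf M=\sum_i(\nabla_{e_i}u)^2,\qquad
\mathsf W=\sum_i\nabla^2_{e_i,ue_i}u,\\
\mathsf N(v,v)=|\nabla_vu|^2,\qquad
\mathsf O(v,v)=\tr\Theta_v^2,\qquad
\mathsf P(v,v)=\tr\big((\nabla_vu)\Theta_v\big).
\end{gather*}

\begin{lem}\label{formulas}
\begin{enumerate}
\item With $\ell=\log\det\Gamma$ and $(\Gamma_{kl})=\Gamma^{-1}$,
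\begin{multline}\label{goldberg}
F(\tilde g)=\int\Big(E\tr\Gamma-(n-2)Ee^{\ell/(n-2)}
+\tfrac12\Gamma_{kl}\nabla_i\Gamma^{jk}\nabla_j\Gamma^{il}\\
-\tfrac14\Gamma^{ij}\tr\big(\Gamma^{-1}(\nabla_i\Gamma)
\Gamma^{-1}\nabla_j\Gamma\big)
+\frac{\Gamma(d\ell,d\ell)}{4(n-2)}\Big).
\end{multline}
\item Let $g_t^{-1}=1+tu+t^2k+O(t^3)$ with $\D u=0$ and
$\delta\Gamma_t=0$. Then $\Ric_{g_t}-Eg_t=t^2\cR+O(t^3)$, where
\begin{equation}\label{ricci}
\cR=\mathsf P-\tfrac12\mathsf O-\tfrac14\mathsf N-\tfrac12\mathsf M
+\tfrac12\mathsf W+\sym(u\,\Ro u)-\tfrac12\D k.
\end{equation}
\end{enumerate}
\end{lem}

\section{The symmetric spaces associated to Jordan algebras}
\label{sec:jordan}

Let $\Jo$ be the Jordan algebra of Hermitian $r\times r$ matrices over
$\R$, $\C$, $\mathbb H$ or $\mathbb O$, and let $d=1,2,4,8$
accordingly. Here $r\geq3$, and $r=3$ if $d=8$. The product is
$x\circ y=\frac12(xy+yx)$ and the inner product is $\tr(x\circ y)$. Let
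$\Jo_0$ be the trace-free part. The symmetric pair
\[\g=\mathfrak k\oplus\mathfrak m,\qquad
\mathfrak k=\mathfrak{der}\,\Jo,\qquad
\mathfrak m=\{\mathrm i\,x\circ{}:x\in\Jo_0\}\cong\Jo_0\]
yields $\SU(r)/\SO(r)$, $\SU(r)$, $\SU(2r)/\Sp(r)$ and $E_6/F_4$,
respectively \cite[\S3]{HSS}. The curvature is
$R(x,y)=[x\circ,y\circ]$, and $n=(r-1)(1+dr/2)$. We use the constants
\[\epsilon=\frac1r,\qquad E=\frac{dr}4,\qquad\kappa=2E+2-d,\qquad
\mu=\kappa+2E,\qquad\tau=\frac\kappa2-2\epsilon.\]
They are positive and satisfy
\begin{equation}\label{constants}
d=4E\epsilon,\qquad2E\tau=E\kappa-d,\qquad\epsilon(n-1)=\tau+E.
\end{equation}
For $x,y\in\Jo_0$, let $L_xy=x*y$ be the trace-free part of $x\circ y$.
The adjoint of $x\mapsto L_x$ is $\sigma(U)=\sum_ie_i*Ue_i$. Put
$J_x=\Ro(x\otimes x)=R(\cdot,x)x$.

\begin{lem}\label{algebra}
The Einstein constant is $E$, and for $x\in\Jo_0$ we have
\begin{gather}
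\tr L_x=0,\qquad\sigma(L_x)=\tau x,\qquad\Ro L_x=\tfrac E2L_x,\qquad
\sigma(J_x)=\tfrac E2x*x,\notag\\
L_x^2=L_{x*x}+\epsilon(|x|^2g-x\otimes x)-J_x,\label{square}\\
\Ro J_x=\tfrac{d-2}4J_x+\tfrac d8(x\otimes x+|x|^2g)
+\tfrac E4L_{x*x}.\label{RJ}
\end{gather}
\end{lem}

\begin{proof}
Formula \eqref{square} is a restatement of
$J_xy=y\circ x^2-x\circ(x\circ y)$. Write $x=\sum x_ic_i$ in a Jordan
frame \cite[Ch.~IV]{FK}, and let $\Pi_{ij}$ be the projection onto the
$d$-dimensional Peirce space $\Jo_{ij}$. Then
\[J_x=\tfrac14\sum_{i<j}(x_i-x_j)^2\Pi_{ij},\]
so $\tr J_x=E|x|^2$. Irreducibility of $\Jo_0$ gives $\tr L_x=0$, and
the trace of \eqref{square} gives $|L_x|^2=\tau|x|^2$. The operator
$\Delta_L-\nabla^*\nabla$ equals $E$ on vectors and $2E-2\Ro$ on
symmetric $2$-tensors, and it commutes with $x\mapsto L_x$. Hence
$\Ro L_x=\frac E2L_x$. Taking adjoints gives $\sigma(J_x)$.

A unit vector $e\in\Jo_{ij}$ has eigenvalues $\pm1/\sqrt2$ and $0$.
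Summing $J_e$ over an orthonormal basis of $\Jo_{ij}$, we find
\[\Ro\Pi_{ij}=\tfrac{d-1}2\Pi_{ij}
+\tfrac d8\sum_{k\neq i,j}(\Pi_{ik}+\Pi_{jk})
+\tfrac d4(c_i-c_j)\otimes(c_i-c_j).\]
Both sides of \eqref{RJ} therefore act on $\Jo_{ij}$ as
$\frac{d-2}{16}(x_i-x_j)^2+\frac E8(x_i^2+x_j^2)+\frac d{16}|x|^2$. On
trace-free diagonal elements $y$, both give the quadratic form
$\frac E4\sum x_i^2y_i^2+\frac d{16}|x|^2|y|^2
+\frac d8\langle x,y\rangle^2$.
\end{proof}

Let $Z$ be the Killing field of $\xi\in\g$ and $A=\nabla Z$. Then $A$
takes values in $\mathfrak k$, and
\[\nabla_xA=R(x,Z),\qquad\nabla^*\nabla Z=EZ.\]
Put $h=L_Z$. Since $A$ is a derivation, $(\nabla_xh)(x,x)=0$, so $h$ is
a trace-free Killing tensor. In particular $\delta h=0$. The map
$\xi\mapsto h$ is the isomorphism $\g\cong\varepsilon(g)$ of Gasqui and
Goldschmidt (see \cite[\S2]{BHMW}). We fix $0\neq\xi\in\Q$ and write
\[f=|Z|^2,\quad Y=Z\otimes Z,\quad J=J_Z,\quad L=L_{Z*Z},\quad
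H=\tfrac12\nabla^2f,\quad B=-A^2=H+J.\]

\begin{lem}\label{onQ}
The function $|A|^2+\frac\kappa2f$ is constant, and
$\sigma(B)=\frac{E-\kappa}2Z*Z$.
\end{lem}

\begin{proof}
At any point, $Z$ and $A$ are given by the components
$\xi_{\mathfrak m}$ and $\xi_{\mathfrak k}$ of a conjugate of $\xi$.

Let $d\leq4$. Then $A=[\alpha,\cdot\,]$ for a skew-Hermitian matrix
$\alpha$, which is trace-free if $d=2$. The conjugate of $\xi$ is the
matrix $\alpha+\frac{\mathrm i}2Z$, or the pair
$\alpha\pm\frac{\mathrm i}2Z$ if $d=2$. Put $y=-\alpha^2$. By
\eqref{cone}, $y+\frac14Z^2$ is a constant multiple of the identity.
For an orthonormal basis of $\Jo$, the matrix units give
\[\sum e_i^2=\tfrac\mu2,\qquad
\sum e_iye_i=(1-\tfrac d2)y+\tfrac d2\tr y,\qquad
\sum e_i\alpha e_i=(\tfrac d2-1)\alpha.\]
Since $Bx=yx+xy+2\alpha x\alpha$, it follows that
$\sum e_i\circ Be_i=2(\kappa-E)y+\frac d2\tr y$. The trace of this
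identity is $|A|^2=2\kappa\tr y$, and its trace-free part is the second
claim.

Let $d=8$, so that $\kappa=E=6$. The module
$\operatorname{Sym}^2\mathfrak f_4=\mathbf1\oplus\mathbf{324}\oplus
\mathbf{1053}$ does not contain $\Jo_0=\mathbf{26}$, hence
$\sigma(B)=0$. Since $\mathfrak f_4$ is simple, $|A|^2$ is a fixed
multiple of $|\xi_{\mathfrak k}|^2$. Schur orthogonality gives
$\int|\xi_{\mathfrak k}|^2=\frac{52}{26}\int f$, while
$\int|A|^2=6\int f$. Thus $|A|^2=3|\xi_{\mathfrak k}|^2$, and
$|A|^2+3f=3|\xi|^2$.
\end{proof}

It follows that $\Delta f=2Ef-2|A|^2$ differs from $\mu f$ by a
constant, and that $\sigma(H)=-\frac\kappa2Z*Z$. Together with
$\nabla^*\nabla Y=2EY-2B$, this gives
\begin{equation}\label{eigen}
\D\,df=\kappa\,df,\quad\D H=\kappa H,\quad\D L=\kappa L,\quad
\D Y=2EY-2H-4J.
\end{equation}
All integrals below will be expressed through
\[a=\int f^2,\qquad w=\frac1\kappa\int|df|^2,\qquad b=\int|Z*Z|^2.\]

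\begin{lem}\label{gram}
We have $b=\frac\tau2w$ and $(H,H)=\frac14\kappa(\kappa+E)w$. Further
$L^2$ products are
\[\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccc}
&Y&J&L&fg\\\hline
H&\frac\kappa4w&-\frac{3\kappa^2}{16}w&-\frac\kappa2b&-\frac\kappa2w\\
J&0&\frac E4b+\frac d4a&\frac E2b&Ea\\
L&b&\frac E2b&\tau b&0
\end{array}\]
Moreover, $f,H,L,Y,J\in\im\D$, and
\begin{align*}
\G(f,f)&=-\frac{a-w}{2E},&
\G(Y,Y)&=\frac{a-w}{2E}+\frac w{2\kappa},\\
\G(Y,J)&=\Big(\frac E{4\kappa}-\frac38\Big)w,&
\G(J,J)&=\frac E2\G(Y,J)+\frac{3\kappa}{32}w.
\end{align*}
\end{lem}

\begin{proof}
The last two rows of the table follow from Lemma~\ref{algebra}. For the
first we use $(H,U)=\frac12(df,\delta U)$. We have
$\delta Y=\frac12df$ and $\delta H=\frac12(\kappa+E)df$. Applying
$\delta$ to the last equation in \eqref{eigen} gives
$\delta J=-\frac{3\kappa}8df$. Since
$[L_x,L_Z]=R(x,Z)-\epsilon(x\otimes Z-Z\otimes x)$,
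\[\delta L(x)=-2\tr(L_xL_ZA)=-\tr([L_x,L_Z]A)
=\tfrac12\nabla_x|A|^2+\epsilon\nabla_xf=-\tfrac\tau2\nabla_xf.\]
Thus $(H,L)=-\frac14\kappa\tau w$. Also
$(H,L)=(\sigma(H),Z*Z)=-\frac\kappa2b$, so $b=\frac\tau2w$.

Put $V=Y+\frac2\kappa H$. Then
\[\D V=2EY-4J,\qquad\D\tr V=-2Ef.\]
The second equation shows $f\in\im\D$ and gives $\G(f,f)$. Let $Y^0$ be
the projection of $Y$ onto $\ker\D$. The first equation gives
$\Ro Y^0=\frac E2Y^0$. Projecting \eqref{RJ} onto $\ker\D$ then yields
$\frac14E\tau Y^0=0$. Hence $Y,J\in\im\D$.

Pairing the equation for $\D V$ with $Y$ and $J$, and using that $\Ro$
is self-adjoint and commutes with $\D$, we get
\begin{align*}
\G(Y,J)&=\tfrac E2\G(Y,Y)-\tfrac14a-\tfrac18w,\\
\G(J,J)&=\tfrac E2\G(Y,J)+\tfrac{3\kappa}{32}w,\\
\G(J,J)&=\G(Y,\Ro J)=\tfrac{d-2}4\G(Y,J)
+\tfrac d8\big(\G(Y,Y)+\G(f,f)\big)+\tfrac E{4\kappa}b.
\end{align*}
After elimination, $\G(Y,Y)$ has the coefficient $\frac14E\tau\neq0$.
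The stated values solve the system.
\end{proof}

\begin{lem}\label{jordanformula}
We have
\[\Phi_4(h)=\frac\mu{64}\Big(da-\kappa^2w
+\frac{(\kappa-E)^2(\kappa+E)}\kappa\,w\Big).\]
\end{lem}

\begin{proof}
We take the curve $\Gamma_t=1+th$. In Lemma~\ref{formulas} we then have
$u=h$ and $k=\frac{\tau f}{2(n-2)}g$. Since $h$ is a Killing tensor,
$\mathsf O=\frac12\mathsf N-\mathsf M$ and
$\mathsf P=-\frac12\mathsf N$. From $\nabla_xh=L_{Ax}$ we obtain
$\mathsf N=\tau B$ and $\mathsf W=-L_{(\Ro h)Z}=-\frac E2L$. By
\eqref{ricci} and \eqref{square}, $\cR=Q+\rho g$ with
\[Q=-\tau B-\tfrac E4L+\tfrac E2h^2=-\tau H+Q',\qquad
\rho=-\frac{\tau\,\D f}{4(n-2)},\]
\[Q'=-\nu J+\tfrac E4L+\tfrac d8(fg-Y),\qquad\nu=\tau+\tfrac E2.\]

Next we expand \eqref{goldberg}. The terms containing $\ell$ contribute
$\frac E4\tr h^4$ and $\frac{\tau^2}{16(n-2)}(f,\D f)$ to $F_4$. The
other two derivative terms contribute the integral of
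\[\tfrac12\langle h^2,\mathsf O\rangle
+\tfrac14h^{ij}\langle\nabla_i(h^2),\nabla_jh\rangle
-\tfrac14\langle\nabla(h^3),\nabla h\rangle.\]
Integrating by parts with $\delta h=0$ and $\nabla^*\nabla h=Eh$, we
get
\[F_4=F_4'+\frac{\tau^2(f,\D f)}{16(n-2)},\qquad
F_4'=\tfrac14(h^2,\mathsf N-2\mathsf M-\mathsf W).\]
Since $\tr Q-\frac\tau4\D f=\frac\tau4\Delta f$, the scalar terms in
Lemma~\ref{quartic} combine to a square:
\begin{equation}\label{three}
\Phi_4(h)=F_4'+\G(Q,Q)-\frac{\tau^2}{32}\G(\Delta f,\Delta f)
=F_4'+\G(Q,Q)-\frac{\tau^2\mu}{32}w.
\end{equation}

To evaluate $F_4'$, define the self-adjoint operator
$\Lambda U=L_{\sigma(U)}+\epsilon((\tr U)g-U)-\Ro U$. By
\eqref{square}, $\Lambda Y=h^2$ and $\Lambda B=\mathsf M$.
Lemma~\ref{algebra} gives
\[\Lambda g=\tau g,\qquad\Lambda L=(\tau-\epsilon-\tfrac E2)L,\qquad
\Lambda J=\tfrac{\tau-E}2J+\tfrac E4L+\tfrac d8(fg-Y),\]
and consequently
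\[\tau h^2-2\Lambda h^2=(E+2\epsilon)h^2
-(\tau-2\epsilon-\tfrac E2)L-\epsilon\tau(fg+Y).\]
By Lemma~\ref{gram},
\begin{align*}
(B,h^2)&=\tfrac{E+\kappa}4b,&(B,L)&=\tfrac{E-\kappa}2b,\\
(B,fg+Y)&=Ea-\tfrac\kappa4w,&(h^2,L)&=(\tau-\epsilon-\tfrac E2)b.
\end{align*}
Therefore
\begin{equation}\label{Fprime}
F_4'=\tfrac14(\tau h^2-2\Lambda h^2,B)+\tfrac E8(h^2,L)
=-\frac{d\tau}{16}a+\frac\tau{32}(E^2+2\kappa\tau+d)w.
\end{equation}

Finally, $\G(H,\cdot)=\frac1\kappa(H,\cdot)$ and
$\G(L,\cdot)=\frac1\kappa(L,\cdot)$. Lemma~\ref{gram} and
\eqref{constants} give $(H,Q')=\frac1{16}\kappa\tau(3\kappa+2E)w$, and
hence
\begin{align}
\G(Q,Q)&=\G(Q',Q')-\frac{\kappa\tau^2}8w,\notag\\
\G(Q',Q')&=\frac{d(4\tau+\mu)}{64}(a-w)
+\Big(\frac{E^2\mu^2}{128\kappa}
+\frac{3\nu}{32}\big((\kappa-2E)\nu-d\big)\Big)w.\label{GQ}
\end{align}
Insert \eqref{Fprime} and \eqref{GQ} into \eqref{three}. The
coefficient of $a$ is $d\mu/64$. In the coefficient of $w$, the terms
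quadratic in $\tau$ add up to $-E\tau^2/4$. After substituting
$2E\tau=E\kappa-d$, that coefficient becomes
\[-\frac{E\mu}{64\kappa}(\kappa^2+E\kappa-E^2)
=\frac\mu{64}\Big(\frac{(\kappa-E)^2(\kappa+E)}\kappa-\kappa^2\Big).
\qedhere\]
\end{proof}

\begin{prop}\label{jordan}
On $\SU(r)/\SO(r)$, $\SU(r)$, $\SU(2r)/\Sp(r)$ and $E_6/F_4$, the
quartic $\Phi_4$ is positive on $\Q\setminus\{0\}$. On $E_6/F_4$, in
the normalization $E=6$,
\[\Phi_4(h)=\tfrac{243}{1568}\|h\|^4.\]
\end{prop}

\begin{proof}
Let $d\leq4$. In the notation of the proof of Lemma~\ref{onQ},
\[\tfrac14|df|^2=|[\alpha,Z]|^2\leq4\langle y,Z^2\rangle
=\tfrac{2\epsilon}\kappa f|A|^2-|Z*Z|^2.\]
We integrate, using $\int f|A|^2=Ea-\frac\kappa2w$ and
$b=\frac\tau2w$. This yields $da\geq\kappa^2w$. For $d=1,2,4$ the
number $\kappa-E$ equals $\frac r4+1$, $\frac r2$, $r-2$, so it is
nonzero. Lemma~\ref{jordanformula} gives $\Phi_4(h)>0$ if $w>0$. If
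$w=0$, the same holds because $a>0$.

Let $d=8$, so that $\kappa=E=6$, $\mu=18$ and $\tau=\frac73$. The basic
invariants of $\mathfrak e_6$ have degrees $2,5,6,8,9,12$. Hence
$\bar f=\int f$ and $a$, which are invariant polynomials in $\xi$ of
degrees $2$ and $4$, are constant on spheres. They therefore equal the
averages of $|\xi_{\mathfrak m}|^2$ and $|\xi_{\mathfrak m}|^4$ over
the sphere of radius $|\xi|$ in $\R^{78}$:
\[\bar f=\frac{26}{78}|\xi|^2,\qquad
a=\frac{26\cdot28}{78\cdot80}|\xi|^4=\frac{21}{20}\bar f^2,\qquad
w=\frac\mu\kappa(a-\bar f^2)=\frac3{20}\bar f^2.\]
Thus $\Phi_4(h)=\frac{18}{64}(8a-36w)=\frac{27}{32}\bar f^2$. It
remains to note that $\|h\|^2=\frac73\bar f$.
\end{proof}

Since $nE=156$ for $E_6/F_4$, Theorem~\ref{main2} now follows from
Proposition~\ref{criterion}.

\section{The complex Grassmannians}\label{sec:grass}

The notation of this section is independent of Section~\ref{sec:jordan}.
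Let $M=\Gr_p(\C^m)$ with $m=p+q$ and $p,q\geq2$. Tangent vectors are
complex $p\times q$ matrices $v$ with $|v|^2=\tr vv^*$. Then $n=2pq$
and $E=2m$. We put
\[x=pq-1,\qquad c=\frac{q-p}x,\qquad z=\frac{m^2-4}x=4+xc^2,\]
\[\zeta=x+4-z=x(1-c^2)=\frac{(p^2-1)(q^2-1)}x.\]
Identify $\g$ with the trace-free Hermitian matrices. By \eqref{cone}
and homogeneity, it suffices to consider $\xi$ with $\xi^2=1$. Along
the tautological splitting of $\C^m$, write
\[\xi=\begin{pmatrix}A&B\\B^*&D\end{pmatrix}.\]
Then
\begin{equation}\label{derivatives}
\nabla_vA=vB^*+Bv^*,\quad\nabla_vB=vD-Av,\quad
\nabla_vD=-v^*B-B^*v.
\end{equation}
We have $AB=-BD$, and we set
\[C=BB^*=1-A^2,\quad C'=B^*B=1-D^2,\quad
\phi=\tr A=-\tr D,\quad b=|B|^2.\]
Here traces of blocks are matrix traces. Hermitian matrices of size $p$
and $q$ act on tangent vectors from the left and right, and
$A\otimes D$ denotes $v\mapsto AvD$. We need three more symmetric
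endomorphisms,
\[Uv=\tr(B^*v)B,\qquad U'v=\tr(v^*B)B,\qquad Vv=Bv^*B.\]
Note that $B\otimes B=\frac12(U+U')$. All contractions are computed
from
\[\sum e_i\Omega e_i^*=2\tr\Omega,\qquad
\sum e_i^*\Omega e_i=2\tr\Omega,\qquad\sum e_i\Omega e_i=0,\]
for matrices $\Omega$ of suitable size. For instance,
\begin{gather*}
\nabla\phi=2B,\quad\nabla b=-4AB,\quad\nabla^2\phi=2(D-A),\\
\dv A=2pB,\quad\dv B=-2m\phi,\quad\dv(AB)=2(mb-pq-\phi^2).
\end{gather*}

Let $u=A-c\phi$. Then $\D u=0$, and both $u$ and $\nabla^2\phi$ are
annihilated by $\delta+\frac12d\tr$. The trace-free tensor
\[h=u+\frac{q(1-pc)}{2m}\nabla^2\phi\]
therefore lies in $\varepsilon(g)$. It is nonzero, since the
coefficients of $A$ and $D$ add up to $1$ and $p,q\geq2$. So
$\xi\mapsto h$ is an isomorphism $\g\cong\varepsilon(g)$.

\begin{lem}\label{moments}
Put $\beta=m^2-9=xz-5$, $y=x-1$ and
$\theta=\dfrac{mpq}{(m^2-1)(m^2-9)}>0$. Then
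\begin{align*}
\textstyle\int b=m\int\phi^2&=\theta\beta,&
\textstyle\int\phi^2b&=\theta y,\\
\textstyle m\int\phi^4&=3\theta y,&
\textstyle m\int\phi\tr(AC)&=\theta(\beta-3y),\\
\textstyle\int\tr C^2&=\theta(\beta-y),&
\textstyle m\int b^2&=\theta(2\beta+(m^2-6)y).
\end{align*}
\end{lem}

\begin{proof}
Integrate the divergences of $\phi B$, $AB$, $\phi^3B$, $\phi bB$,
$\phi^2AB$, $bAB$ and $\tr(AC)B$. This gives
\begin{gather*}
\textstyle\int b=m\int\phi^2,\qquad\int(mb-\phi^2)=pq,\qquad
m\int\phi^4=3\int\phi^2b,\\
\textstyle\int b^2=\int(2\phi\tr(AC)+m\phi^2b)=\int(pq\phi^2+\phi^4),\\
\textstyle2\int(b-\tr C^2)=\int b(mb-pq-\phi^2),\qquad
\int(3\tr C^2-2b)=m\int\phi\tr(AC).
\end{gather*}
For $m\geq4$, the stated values are the unique solution.
\end{proof}

Let $\Pi$ be the flip of $\C^m\otimes\C^m$. The Casimir element
corresponding to our metric is built from
$\sum_a\xi_a\otimes\xi_a=-2\Pi$, where $(\xi_a)$ is an orthonormal
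basis of $\mathfrak u(m)$. Since $\xi^2=1$, it follows that
\[\D(\xi\otimes\xi)=4m\,\xi\otimes\xi+8\Pi(\xi\otimes\xi-1).\]
Contracting blocks of this identity yields $\D1=-4m$ and
\begin{equation}\label{Daction}
\begin{aligned}
\D V&=4mV+8U',&\D U'&=4mU'+8V,\\
\D U&=4mU+8A\otimes D-8,&\D(A\otimes D)&=4mA\otimes D+8U,\\
\D C&=4mC-8\phi A-8q,&\D(\phi A)&=4m\phi A-8C,\\
\D C'&=4mC'+8\phi D-8p,&\D(\phi D)&=4m\phi D+8C',\\
\D b&=4mb-8\phi^2-8pq,&\D\phi^2&=4m\phi^2-8b.
\end{aligned}
\end{equation}
As $m>2$, all of these tensors lie in $\im\D$.

We now choose the curve. With $X=\cosh t+A\sinh t$, let
\[g_t^{-1}=(\det X)^{-c}X,\qquad\text{so that}\qquad
\Gamma_t=(\det X)^{-p}X.\]
Here $\det$ is the determinant of a $p\times p$ matrix. Since
$\dv X=2p\sinh t\,B$ and $X\nabla\log\det X=2\sinh t\,B$, we have
$\delta\Gamma_t=0$. Moreover,
\begin{equation}\label{logdet}
\log\det X=t\phi+\tfrac{t^2}2b-\tfrac{t^3}3\tr(AC)
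+t^4\big(\tfrac16b-\tfrac14\tr C^2\big)+O(t^5).
\end{equation}

\begin{lem}\label{grassricci}
For this curve, $\cR=Q_-+Q_++\rho g$ with
\[Q_-=-mV+(z-2)U',\qquad Q_+=(z-3)U-\hat C,\qquad
\rho=m-(z-3)b-\frac{z-4}x\psi,\]
where $\hat C=pC+qC'$ and $\psi=m\phi^2$.
\end{lem}

\begin{proof}
We have $g_t^{-1}=1+tu+t^2k+O(t^3)$ with
$k=\frac12-c\phi A+\frac c2(c\phi^2-b)$. From
$\nabla_vu=vB^*+Bv^*-2c\langle B,v\rangle$ and \eqref{derivatives},
\begin{align*}
\mathsf M&=(2p-8c)C+(2+4c^2)b,\\
\mathsf N&=4q(V+C')+8qc(pc-2)B\otimes B,\\
\mathsf O&=2pV+2U+4c^2B\otimes B-4c(V+C'),\\
\mathsf P&=4(1-pc+c^2)B\otimes B-2c(V+C'),\\
\mathsf W&=-4(\phi+qA)u+4c\big((1-mc)\phi^2+q(p-b)\big),\\
\Ro u&=\tfrac12\nabla^*\nabla u=2qu+2(1-pc)\phi.
\end{align*}
By \eqref{Daction},
\[-\tfrac12\D k=m+2mc\phi A-4cC-(mc^2+2c)\phi^2+(2c^2+mc)b-2cpq.\]
Insert these into \eqref{ricci} and use $(q-p)c=xc^2=z-4$.
\end{proof}

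\begin{lem}\label{grassF}
For this curve, $F_4=-\dfrac{\theta\zeta^2}{2x}(x^2-x-1)$.
\end{lem}

\begin{proof}
Put $\Xi=\sinh^2t\,\tr(X^{-1}C)$ and $I_s=\int(\det X)^{-s}$. We have
$\ell=2q(1-p^2)\log\det X$, so $e^{\ell/(n-2)}=(\det X)^{c-p}$. By
\eqref{derivatives}, the three derivative terms in \eqref{goldberg}
equal $(\det X)^{-p}\,\Xi$ times
\[2(1-p^2),\qquad2pq(1-p^2),\qquad\frac{2q^2(p^2-1)^2}x.\]
These numbers add up to $-2\zeta$. Integrating the divergence of
$(\det X)^{-p}B$ shows that
\[\mathcal K:=\int(\det X)^{-p}\,\Xi
=-\frac mp\sinh t\int\phi(\det X)^{-p}.\]
As $E\tr\Gamma_t=4mq(\det X)^{-p}(p\cosh t+\phi\sinh t)$, we obtain
\[F(g_t)=4mpq\cosh t\,I_p-(4pq+2\zeta)\mathcal K-4mx\,I_{p-c}.\]
Since $\xi$ is conjugate to $-\xi$, all terms are even in $t$. With
$\lambda=s(m-s)$, formula \eqref{logdet} and Lemma~\ref{moments} give
\begin{align*}
mI_s&=m-\tfrac12\theta\lambda\beta t^2
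+\theta\big(\tfrac1{12}\lambda(\beta-3y)+\tfrac18\lambda^2y\big)t^4
+O(t^6),\\
\mathcal K&=\theta\beta t^2
-\theta\big(\tfrac16\beta-y+\tfrac12pqy\big)t^4+O(t^6).
\end{align*}
Here $\lambda=pq$ for $s=p$, and $\lambda=pq\zeta/x$ for $s=p-c$.
Writing $P=pq=x+1$, we arrive at
\begin{multline*}
\frac{F_4}{4\theta}=\frac{(\beta+8)\beta}{24}
+P^2\Big(\frac{Py}8-\frac\beta6-\frac y4\Big)
+\Big(P+\frac\zeta2\Big)\Big(\frac\beta6-y+\frac{Py}2\Big)\\
-\frac{P\zeta(\beta-3y)}{12}-\frac{P^2\zeta^2y}{8x}.
\end{multline*}
Substitute $y=P-2$ and $\beta=(P+4)y-x\zeta$. The terms of degree $0$
and $1$ in $\zeta$ cancel. What remains is
$\frac{\zeta^2}{8x}(x^3-P^2y)=-\frac{\zeta^2}{8x}(x^2-x-1)$.
\end{proof}

\begin{prop}\label{grass}
For $\xi^2=1$ we have
\[\Phi_4(h)=\theta\zeta\Big(4\zeta-2x-\frac{5\zeta^2}{xz}\Big)>0.\]
\end{prop}

\begin{proof}
By \eqref{Daction}, the operator $4xz\,\D^{-1}=4(m^2-4)\D^{-1}$ acts as
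\begin{align*}
V&\mapsto mV-2U',&U'&\mapsto mU'-2V,\\
U&\mapsto mU-2A\otimes D-2,&1&\mapsto-xz/m,\\
C&\mapsto mC+2\phi A-2q,&C'&\mapsto mC'-2\phi D-2p,\\
b&\mapsto mb+2\phi^2-2pq,&\psi&\mapsto m\psi+2mb-4pq.
\end{align*}
The endomorphisms $V$ and $U'$ are complex antilinear, hence orthogonal
to the complex linear ones. The other pointwise products are
\begin{gather*}
|U|^2=|U'|^2=|V|^2=2b^2,\qquad\langle V,U'\rangle=2\tr C^2,\\
\langle U,\Omega\otimes\Omega'\rangle=2\tr(B^*\Omega B\Omega'),\qquad
\langle\Omega_1\otimes\Omega_1',\Omega_2\otimes\Omega_2'\rangle
=2\tr(\Omega_1\Omega_2)\tr(\Omega_1'\Omega_2').
\end{gather*}
Write $\{\cdot,\cdot\}=\frac{4z}\theta\G$. Lemma~\ref{moments} gives,
for tensors,
\begin{gather*}
\{U,U\}=\{U',U'\}=\{V,V\}=2z(x-1),\qquad m\{V,U'\}=2z(xz-3x-2),\\
\{U,\hat C\}=2(xz-2)(z-5),\qquad
\{\hat C,\hat C\}=2(x+1)(xz^2-7xz-4z+30),
\end{gather*}
and for functions,
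\begin{gather*}
\{b,b\}=10-(x+1)z,\quad\{b,\psi\}=20-(x+3)z,\quad
\{\psi,\psi\}=40+(x-9)z,\\
\{m,b\}=\{m,\psi\}=-z(xz-5),\qquad
\{m,m\}=-\frac{z(xz+3)(xz-5)}{x+1}.
\end{gather*}
The tensor $Q=Q_-+Q_+$ has $\tr Q=2(z-2x-5)b$. Lemma~\ref{quartic} now
reads $\Phi_4(h)=F_4+\frac\theta{2z}(T_-+T_++T_0)$, where
\[T_\pm=\tfrac12\{Q_\pm,Q_\pm\},\qquad
T_0=-\tfrac14\{\tr Q,\tr Q\}-x\{\rho,\tr Q\}-x(x+1)\{\rho,\rho\}.\]
Inserting Lemma~\ref{grassricci} and $m^2=xz+4$, we find
\begin{align*}
T_-&=-(x+1)z^3+(x^2+5x+8)z^2-4(x+4)z,\\
T_+&=-(x+1)z^3+(x^2+11x+10)z^2-(7x^2+32x+45)z+30(x+3),\\
xT_0&=3(x^2+3x+3)z^3-(4x^3+34x^2+102x+112)z^2\\
&\quad+(x^4+18x^3+121x^2+405x+464)z-10(x^3+15x^2+57x+64).
\end{align*}
With $\zeta=x+4-z$, the sum is
\[x(T_-+T_++T_0)=\zeta^2\big((x^2+7x+9)z-10(x+4)\big)-4x^2z\zeta.\]
Adding the value of $F_4$ from Lemma~\ref{grassF} gives the formula.

Since $p,q\geq2$, we have $|c|<\frac12$, so $\frac34x<\zeta\leq x$.
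Also $z\geq4$. Therefore
\[4\zeta-2x-\frac{5\zeta^2}{xz}\geq\frac{11}4\zeta-2x>\frac x{16}>0.
\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
Infinitesimal deformations, and curves that are Einstein to a given
order, lift to the universal cover. If the cover is not listed in
Theorem~\ref{linear}, then $\varepsilon(g)=0$, and $g$ is rigid by
Koiso's criterion \cite[Ch.~12]{Be}. Otherwise Propositions
\ref{jordan} and \ref{grass} show that $\Phi_4>0$ on
$\Q\setminus\{0\}$. The theorem follows from
Proposition~\ref{criterion} and Lemma~\ref{reduction}.
\end{proof}

\appendix
\section{Appendix}
\subsection{Proofs of general statements}

We write $\mathcal E(\tilde g)=\Ric_{\tilde g}-E\tilde g$. The gradient
of $F$ at $\tilde g$ is
$-\mathcal E+\frac12(\tr_{\tilde g}\mathcal E)\tilde g$. By the
Lichnerowicz--Obata theorem, the operators $\Delta-E$ and
$(n-1)\Delta-nE$ are invertible on functions.

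\begin{proof}[Proof of Lemma~\ref{reduction}]
We work in H\"older spaces of sufficiently high order. By Ebin's slice
theorem \cite{Eb}, every metric near $g$ is isometric to one of the
form $g+u$ with $\delta u=0$ and $u$ small. The space $\ker\delta$ is
the direct sum of the tt-tensors and the tensors
$\nabla^2\varphi+(\Delta\varphi-E\varphi)g$, because the latter have
trace $((n-1)\Delta-nE)\varphi$. The Hessian of $F$ acts as
$-\frac12\D$ on the first summand and as
$\varphi\mapsto\frac{n-2}2(\Delta-E)\varphi$ on the second (cf.\
\cite[4.60]{Be}). It is thus a self-adjoint Fredholm operator on
$\ker\delta$ with kernel $\varepsilon(g)$.

Let $\mathcal V$ be the orthogonal complement of $\varepsilon(g)$ in
$\ker\delta$. By the implicit function theorem, for small
$h\in\varepsilon(g)$ there is a unique small $\chi(h)\in\mathcal V$
such that $dF$ vanishes on $\mathcal V$ at $g+h+\chi(h)$. The map
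$\chi$ is smooth and equivariant, and $\chi(h)=O(|h|^2)$. Define
$\Phi(h)=F(g+h+\chi(h))$.

A solution of $\mathcal E(g+u)=0$ with $\delta u=0$ and $u$ small has
the form $u=h+\chi(h)$ with $d\Phi(h)=0$. A solution in the slice of a
quotient lifts to such a solution. Nearby Einstein metrics can be
rescaled to have Einstein constant $E$, so the first statement follows.

Let $g_t$ be as in the third statement. Symmetric $2$-tensors split as
$\im\delta^*\oplus\ker\delta$. Pulling back by diffeomorphisms order by
order and discarding terms of order $t^5$, we may assume
$g_t=g+h_t+v_t$ with $v_t\in\mathcal V$ and
$h_t=th+O(t^2)\in\varepsilon(g)$. As the gradient of $F$ along $g_t$ is
$O(t^3)$, we get $v_t=\chi(h_t)+O(t^3)$. Hence
\[F(g_t)=\Phi(h_t)+O(t^5),\qquad d\Phi(h_t)=O(t^3).\]
The second equation gives $d\Phi_3(h)=0$. Then $\Phi_3(h_t)=O(t^5)$,
and the expansion of $F(g_t)$ follows.

Conversely, suppose that $d\Phi_3(h)=0$. Along $g+th+\chi(th)$, the
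gradient of $F$ is $O(t^2)$. Its $t^2$ coefficient is orthogonal to
$\ker\delta$, and it is divergence-free by the Bianchi identity. So it
vanishes. The $2$-jet of this curve is smooth by elliptic regularity,
and thus $h\in\Q$. This proves the second and third statements.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{criterion}]
Suppose that $\xi_j\to0$ are nonzero critical points of $\Phi$. After
conjugating and passing to a subsequence, we may assume that they lie
in a fixed Cartan subalgebra and that $\xi_j/|\xi_j|\to\xi$. Then
$d\Phi_3(\xi)=0$, so $\xi\in\Q$ and $\Phi_4(\xi)>0$. We claim that
\begin{equation}\label{claim}
\Phi_3(\xi_j)=o(|\xi_j|^4).
\end{equation}
Given this, Euler's identity
\[0=d\Phi(\xi_j)\xi_j=3\Phi_3(\xi_j)+4\Phi_4(\xi_j)+O(|\xi_j|^5)\]
implies $\Phi_4(\xi)=0$, a contradiction.

For $\mathfrak e_6$ there is nothing to prove. Otherwise, consider a
simple ideal $\mathfrak{su}(m)$, and let
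$\eta_j=\mathrm i\operatorname{diag}(x_1,\dots,x_m)$ be the component
of $\xi_j$ in it. Its contribution to $\Phi_3(\xi_j)$ is
$\gamma\sum x_k^3$ with a constant $\gamma\neq0$.

Assume first that the component of $\xi$ in this ideal is nonzero. By
\eqref{cone}, it has two opposite eigenvalues, each of multiplicity
$m/2$. Invariance under the transposition $(kl)$ gives
\[0=(\partial_k-\partial_l)\Phi(\xi_j)
=(x_k-x_l)\big(3\gamma(x_k+x_l)+O(|\xi_j|^2)\big).\]
If $k$ and $l$ belong to the same eigenvalue of $\xi$, the second
factor is nonzero for large $j$, so $x_k=x_l$. Since $\eta_j$ is
trace-free, it too has two opposite eigenvalues of equal multiplicity.
Thus $\sum x_k^3=0$.

Assume next that the component of $\xi$ vanishes, so that
$\eta_j=o(|\xi_j|)$. By invariance, the derivative of $\Phi-\Phi_3$
along this ideal vanishes at all points whose component in it is zero.
It also vanishes to third order at the origin, so at $\xi_j$ it is
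$O(|\eta_j||\xi_j|^2)$. The equation $d\Phi(\xi_j)\eta_j=0$ then gives
$\sum x_k^3=O(|\eta_j|^2|\xi_j|^2)=o(|\xi_j|^4)$. This proves
\eqref{claim}.

If $h$ is integrable to third order along $g_t$, then $h\in\Q$ and
$\frac d{dt}F(g_t)=O(t^4)$. By Lemma~\ref{reduction}, $\Phi_4(h)=0$,
and so $h=0$.

Finally, let $h\in\Q$ and choose $g_t$ with $\dot g_0=h$ and
$\mathcal E(g_t)=O(t^3)$. Since $(n-1)\Delta-nE$ is invertible, there
are functions $\varphi_t=O(t^3)$ such that $\hat g_t=e^{\varphi_t}g_t$
has scalar curvature $nE$. By Lemma~\ref{reduction},
\[2E\,\frac{\Vol(M,\hat g_t)}{\Vol(M,g)}=F(\hat g_t)
=2E+\Phi_4(h)t^4+O(t^5).\]
Rescaling $\hat g_t$ to the volume of $g$ gives a curve in $\Sl$ with
scalar curvature $nE+\Phi_4(h)t^4+O(t^5)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{quartic}]
Put $\cR=Q+\rho g$ and $k=2\D^{-1}\cR$. The Bianchi identity gives
$\delta\cR+\frac12d\tr\cR=0$, so the same holds for $k$. For such a
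tensor, $\mathcal E'_g(k)=\frac12\D k=\cR$. Hence
\[\mathcal E(g_t-st^2k)=(1-s)t^2\cR+O(t^3),\qquad0\leq s\leq1.\]
Integrating the gradient of $F$ over $s$ yields
\[F(g_t-t^2k)-F(g_t)
=t^4\big(\G(\cR,\cR)-\tfrac12\G(\tr\cR,\tr\cR)\big)+O(t^5).\]
Apply Lemma~\ref{reduction} to $g_t-t^2k$ and expand $\cR=Q+\rho g$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{formulas}]
Write $\tilde\nabla=\nabla+\mathcal C$. One integration by parts shows
that the total scalar curvature of $\tilde g$ is the integral of
\[\Gamma^{ij}\big(Eg_{ij}+\mathcal C^k_{il}\mathcal C^l_{jk}
-\mathcal C^k_{ij}\mathcal C^l_{kl}\big)\]
against $\vol_g$. The quadratic part is a pointwise expression in
$\Gamma$ and $\nabla\Gamma$. Written in these variables, it is
Goldberg's form of the Einstein Lagrangian \cite{Go}, namely the sum of
the three derivative terms in \eqref{goldberg}. Moreover,
$\vol_{\tilde g}=e^{\ell/(n-2)}\vol_g$.

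The condition $\delta\Gamma=0$ says that the DeTurck vector field
$\tilde g^{ij}\mathcal C^k_{ij}$ vanishes. In this gauge,
\cite[Lemma~2.1]{Sh} gives
\begin{multline*}
-2(\Ric_{\tilde g})_{ij}=\tilde g^{ab}\nabla_a\nabla_b\tilde g_{ij}
-2\sym\big(\tilde g\,\Ro(\tilde g^{-1})\big)_{ij}
+\tilde g^{ab}\tilde g^{kl}\big(
\tfrac12\nabla_i\tilde g_{ka}\nabla_j\tilde g_{lb}
+\nabla_a\tilde g_{jk}\nabla_l\tilde g_{ib}\\
-\nabla_a\tilde g_{jk}\nabla_b\tilde g_{il}
-\nabla_j\tilde g_{ka}\nabla_b\tilde g_{il}
-\nabla_i\tilde g_{ka}\nabla_b\tilde g_{jl}\big).
\end{multline*}
Insert $\tilde g=1-tu+t^2(u^2-k)+O(t^3)$. The first order term of
$\mathcal E$ is $-\frac12\D u=0$. At second order,
\[-2\cR=\D k-\nabla^*\nabla(u^2)-\mathsf W+2\sym(u\,\Ro u)
+\tfrac12\mathsf N+\mathsf O-\mathsf M-2\mathsf P.\]
Since $\nabla^*\nabla(u^2)=4\sym(u\,\Ro u)-2\mathsf M$, this is
\eqref{ricci}.
\end{proof}

\begin{thebibliography}{99}
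\bibitem{BHMW} W.~Batat, S.~J.~Hall, T.~Murphy, J.~Waldron,
\emph{Rigidity of $SU_n$-type symmetric spaces}, arXiv:2102.07168.
\bibitem{Be} A.~L.~Besse, \emph{Einstein Manifolds}, Springer, 1987.
\bibitem{DG} A.~Derdzinski, \'S.~R.~Gal, \emph{Indefinite Einstein
metrics on simple Lie groups}, Indiana Univ. Math. J. 63 (2014).
\bibitem{Eb} D.~G.~Ebin, \emph{The manifold of Riemannian metrics},
Proc. Sympos. Pure Math. 15 (1970), 11--40.
\bibitem{FK} J.~Faraut, A.~Kor\'anyi, \emph{Analysis on Symmetric
Cones}, Oxford University Press, 1994.
\bibitem{Go} J.~N.~Goldberg, \emph{Conservation laws in general
relativity}, Phys. Rev. 111 (1958), 315--320.
\bibitem{Ha} S.~J.~Hall, \emph{The Fubini--Study metric on an `odd'
Grassmannian is rigid}, arXiv:2403.18757.
\bibitem{HSS} S.~J.~Hall, P.~Schwahn, U.~Semmelmann, \emph{Sandwich
operators and Einstein deformations of compact symmetric spaces related
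to Jordan algebras}, arXiv:2412.08770.
\bibitem{Ko1} N.~Koiso, \emph{Rigidity and stability of Einstein
metrics -- the case of compact symmetric spaces}, Osaka J. Math. 17
(1980), 51--73.
\bibitem{Ko2} N.~Koiso, \emph{Rigidity and infinitesimal deformability
of Einstein metrics}, Osaka J. Math. 19 (1982), 643--668.
\bibitem{LZ} Y.~Li, W.~Zhang, \emph{Rigidity of complex projective
spaces in Ricci shrinkers}, Calc. Var. Partial Differential Equations
62 (2023).
\bibitem{Na} P.-A.~Nagy, \emph{Third order Einstein deformations for
K\"ahler-Einstein metrics}, arXiv:2606.04501.
\bibitem{NS} P.-A.~Nagy, U.~Semmelmann, \emph{Second order Einstein
deformations}, arXiv:2305.07391.
\bibitem{Sc} P.~Schwahn, \emph{Stability of Einstein metrics on
symmetric spaces of compact type}, Ann. Global Anal. Geom. 61 (2022).
\bibitem{SS1} P.~Schwahn, U.~Semmelmann, \emph{On the rigidity of the
complex Grassmannians}, arXiv:2403.04681.
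\bibitem{SS2} P.~Schwahn, U.~Semmelmann, \emph{Einstein metrics, their
moduli spaces and stability}, arXiv:2507.18463.
\bibitem{SW} U.~Semmelmann, G.~Weingart, \emph{Stability of compact
symmetric spaces}, J. Geom. Anal. 32 (2022).
\bibitem{Sh} W.-X.~Shi, \emph{Deforming the metric on complete
Riemannian manifolds}, J. Differential Geom. 30 (1989), 223--301.
\end{thebibliography}

\end{document}
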